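# Finiteness of CM Jacobians with few simple factors, in all genera at once

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that only finitely many curves, of all genera $g\ge2$ together, have field of moduli $\mathbb Q$ and Jacobian geometrically isogenous to a power of a CM elliptic curve. The same holds when the field of moduli has degree polynomial in $g$ and the Jacobian is any CM abelian variety whose distinct simple factors have bounded total dimension.

## 1. Introduction

A *curve* is a smooth connected projective curve over $\mathbb C$, unless another base is named. We write $J(C)$ for its Jacobian. We write $d(C)$ for the degree of its field of moduli, that is, the number of isomorphism classes among its $\operatorname{Aut}(\mathbb C)$-conjugates. The *reduced dimension* of an abelian variety is the sum of the dimensions of its pairwise non-isogenous simple factors. Thus $E^g$ has reduced dimension $1$.

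### Previous results

Gélin, Howe and Ritzenthaler [GHR] found, under GRH, the 46 genus-2 curves with field of moduli $\mathbb Q$ whose Jacobian is the square of an elliptic curve with CM by a maximal order. Narbonne [Na], with Fité and Guitart, removed GRH and treated products of such elliptic curves in genus 2 and 3. Orr and Skorobogatov [OS], using Tsimerman's work [Ts], proved that for *fixed* $g$ only finitely many principally polarized CM abelian varieties are defined over number fields of bounded degree.

Whether the genus itself is bounded is an instance of two open problems. One is the question of Ekedahl and Serre [ES] on completely decomposable Jacobians. The other is Coleman's problem on the scarcity of CM Jacobians in large genus.

The closest result I know is due to Chen, Lu and Zuo [CLZ], who follow Kukulies [Ku]. They bound the genus of curves over a number field $F$ of bounded degree whose Jacobian is $F$-isogenous to a power of a CM elliptic curve defined over $F$. They also treat products of fixed factors satisfying Sato–Tate equidistribution.

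Requiring the decomposition to be defined over $F$ confines the factors to a finite set. For geometric decompositions, which are the subject of [GHR] and [ES], this fails. Every CM elliptic curve is a geometric factor of its Weil restriction to $\mathbb Q$.

### New results

**Theorem 1.** *Fix $r,a\ge1$. Up to isomorphism there are only finitely many curves $C$, of arbitrary genus $g\ge2$, such that $J(C)$ is a CM abelian variety of reduced dimension at most $r$ and $d(C)\le g^a$.*

Nothing is assumed about the CM fields, the endomorphism rings, or the field over which the Jacobian decomposes. The bound on the reduced dimension cannot be dropped, as the curves $y^2=x^n+1$ show.

The proof uses one recent result, at one point in §5.

> **(Z)** There is a $\beta<1$ such that no Dedekind zeta function vanishes in $\operatorname{Re}s>\beta$.

This is the theorem of Cureton and Thorner [CT], with $\beta=31/32$. For products of elliptic curves we need it only for Dirichlet $L$-functions [OA]. These two works are preprints accompanied by Lean formalizations, and I use them as black boxes. *If the simple factors of $J(C)$ are restricted to a fixed finite set of isogeny classes, our proof does not use (Z).*

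**Corollary 2.** *Fix $d,r,t$. Each of the following classes contains only finitely many curves of genus at least $2$, up to isomorphism.*

1. *Curves with $d(C)\le d$ whose Jacobian is isogenous to a power of a CM elliptic curve. Equivalently [Be], $d(C)\le d$ and $C\times C$ has maximal Picard number.*
2. *Curves with $d(C)\le d$ whose Jacobian is isogenous to a product of CM elliptic curves with at most $r$ different CM fields.*
3. *Curves with $d(C)\le d$ whose Jacobian is CM with Mumford–Tate group of dimension at most $t$.*
4. *Galois covers of $\mathbb P^1$ branched over three points whose Jacobian is CM of reduced dimension at most $r$.*

*Proof.* Parts 1 and 2 are immediate. In part 3, the characters of the Mumford–Tate torus on $H_1$ take the values $0,1$ on the conjugates of the Hodge cocharacter. These conjugates span the cocharacter space, so there are at most $2^t$ characters. Hence the reduced dimension is at most $2^{t-1}$.

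In part 4, the conjugates of a three-point cover with group $H$ are again such covers. There are at most $|H|^2\le(84g)^2$ of them. ∎

We do not settle the Ekedahl–Serre question itself, since the CM hypothesis and the bounds on $d(C)$ and on the reduced dimension are all used.

### Method

As in [Ku] and [CLZ], we play the stable Faltings height $h(J)$ against bad reduction. The Galois action gives $h(J)\le g^{1+o(1)}$ (§§3–4). At superspecial primes $p\approx\sqrt g/10$, the curve breaks into a tree of components of small genus.

The difficulty is that semistable reduction may require a highly ramified extension. The edges of the tree could then be so short that they contribute almost nothing to $h(J)$. We rule this out in two steps. The Galois action produces an automorphism of the reduced Jacobian whose large fixed part deforms trivially modulo $p$ (§§5–6). A geometric argument shows that this forces the components apart (§2). The result is $h(J)\gg g^{1.44}$, a contradiction for large $g$.

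## 2. Components that stay apart

Let $k=\overline{\mathbb F}_p$. Let $O$ be the ring of integers of a finite extension of $W(k)[1/p]$, with uniformizer $\pi$ and $pO=\pi^eO$. Put $R=O/pO$, which is a $k$-algebra.

Let $\mathcal X/O$ be a regular semistable curve with smooth generic fibre, whose special fibre $Y$ is a tree of smooth curves. Write $g_c$ for the genus of a component $c$. Give each edge of the dual tree length $1/e$. Distances between components of positive genus do not change when $O$ is enlarged.

The first lemma is a quantitative form of the principle that contracted components of positive genus obstruct the smoothing of a stable map (see for instance [EkS]).

**Lemma 3.** *Let $\varphi:\mathcal X_R\to Q$ be a $k$-morphism to a projective $k$-variety. Let $X\ne\emptyset$ be the set of components of $Y$ not contracted by $\varphi$, and let $\tilde X$ be their disjoint union. Suppose that the cokernel of $\mathcal O_Q\to\varphi_*\mathcal O_{\tilde X}$ has length at most $\delta$, where $\delta$ is an integer. Then the contracted components at distance less than $1/(2\delta+2)$ from $X$ have total genus at most $\delta$.*

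*Proof.* Let $g'$ be the total genus of all contracted components. Let $\mathcal N$ be a high power of an ample line bundle on $Q$. As $\mathcal X$ is a relative curve, $\varphi^*\mathcal N$ lifts to a line bundle $\mathcal L$ on $\mathcal X$. It has large degree on each member of $X$ and is trivial on the other components. In particular $h^1(Y,\mathcal L)\ge g'$.

We have $\varphi_*\mathcal O_Y\subset\varphi_*\mathcal O_{\tilde X}$. By Serre vanishing, the image of $H^0(Q,\mathcal N)$ in $H^0(Y,\mathcal L)$ therefore has codimension at most $\delta$. These sections lift to $\mathcal X_R$.

Represent $R\Gamma(\mathcal X,\mathcal L)$ by a diagonal map of free $O$-modules. Then $H=H^1(\mathcal X,\mathcal L)$ is a sum of $h^1(Y,\mathcal L)$ nonzero cyclic modules. The number of these of length less than $e$ equals the codimension in $H^0(Y,\mathcal L)$ of the sections that lift to $\mathcal X_R$. Consequently
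$$\pi^{e-1}H\ \text{ needs at least }g'-\delta\text{ generators.}\tag{1}$$

Suppose the conclusion fails. Choose contracted components $c_1,\dots,c_{\delta+1}$, each $c$ occurring at most $g_c$ times, and $x_i\in X$ with $\operatorname{dist}(x_i,c_i)<1/(2\delta+2)$. Let $f_i(c)$ be the number of edges common to the paths from $x_i$ to $c_i$ and from $x_i$ to $c$. The divisor $D_i=\sum_cf_i(c)\,c$ has degree $1$ on $x_i$, degree $-1$ on $c_i$, and degree $0$ elsewhere.

The coefficients of $D=2\sum D_i$ lie between $0$ and $e-1$. So $\mathcal M=\mathcal L(-D)$ satisfies $\pi^{e-1}\mathcal L\subset\mathcal M\subset\mathcal L$. The image of $H^1(\mathcal X,\mathcal M)$ in $H$ thus contains $\pi^{e-1}H$, and (1) gives
$$h^1(Y,\mathcal M)\ge g'-\delta.$$

Root the tree at a member $x$ of $X$. For $c\neq x$, let $y_c$ be the node of $c$ leading to $x$. Adding components one at a time gives
$$h^1(Y,\mathcal M)\le h^1(x,\mathcal M)+\sum_{c\ne x}h^1(c,\mathcal M(-y_c)).$$
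The terms belonging to $X$ vanish because the degrees are large. If a contracted $c$ occurs $b$ times among the $c_i$, then $\mathcal M(-y_c)$ has degree $2b-1$ on $c$. By Clifford's theorem and Riemann–Roch, its $h^1$ is at most $g_c-b$. Hence $h^1(Y,\mathcal M)\le g'-\delta-1$, a contradiction. ∎

For a set $\Sigma$ of components of positive genus, put $J_\Sigma=\prod_{c\in\Sigma}J(c)$. An *Abel–Jacobi map* $Y\to J_\Sigma$ is a morphism that contracts the other components and restricts on each $c\in\Sigma$ to a translate of the usual embedding in the factor $J(c)$.

**Proposition 4.** *Let $\mu\ge1$ be an integer with $p>10\mu+1$. Let $J_\Sigma\to A'$ be an isogeny whose degree has $p$-adic valuation at most $\mu$. Suppose its composite with an Abel–Jacobi map extends to a $k$-morphism $\mathcal X_R\to A'$. Then every $\Sigma'\subset\Sigma$ of diameter less than $1/(486\mu^3)$ has total genus at most $\max_cg_c+242\mu^3$.*

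*Proof.* Let $K$ be the connected component of the kernel of the isogeny. For $X\subset\Sigma$, let $K_X$ be the projection of $K$ to $J_X$. It is infinitesimal of order at most $p^\mu$.

Since $J_\Sigma/K\to A'$ is étale, the map $Y\to J_\Sigma/K$ extends to $\mathcal X_R$. Projecting, we obtain
$$\varphi_X:\mathcal X_R\to Q_X=J_X/K_X,$$
which contracts exactly the components outside $X$.

*Case 1: every member of $\Sigma'$ has genus at most $5\mu$.* We may assume $|\Sigma'|\ge2\mu+1$. Start with any $X\subset\Sigma'$ of size $2\mu+1$. Whenever $K_X$ has nontrivial scheme-theoretic intersection with $J_{\{c,c'\}}$, for some $c,c'\in X$ (possibly equal), delete $c$ and $c'$ from $X$. Each deletion divides $|K_X|$ by at least $p$. So the process stops with $X\neq\emptyset$.

Now every $J_{\{c,c'\}}$ embeds in $Q_X$. The members of $X$ therefore map isomorphically onto smooth curves, any two of which meet at most once and with distinct tangents. A point with $b$ such branches contributes at most $\binom b2$ to the length in Lemma 3, as one sees by a general projection to the plane. So Lemma 3 applies with $\delta=\mu(2\mu+1)$. The total genus of $\Sigma'$ is at most $5\mu(2\mu+1)+\delta\le18\mu^2$.

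*Case 2: some $c\in\Sigma'$ has genus greater than $5\mu$.* Take $X=\{c\}$. The map $c\to Q_X$ is injective on points. The pullbacks of invariant $1$-forms form a subspace $\Omega\subset H^0(c,\omega_c)$ of codimension $\dim\operatorname{Lie}K_X\le\mu$.

Let $D$ be the reduced divisor of points where the map is not an immersion. All forms in $\Omega$ vanish on $D$. Riemann–Roch and Clifford's theorem give
$$\deg D+1-\mu\le h^0(D)\le\tfrac12\deg D+1,$$
so $\deg D\le2\mu$.

Fix $y\in D$. Call a Weierstrass gap at $y$ *visible* if it equals $1+\operatorname{ord}_y\eta$ for some $\eta\in\Omega$. At most $\mu$ gaps are invisible.

Every visible gap $b<p$ is the order at $y$ of a formal function pulled back from $Q_X$. Indeed, invariant forms are closed, and a closed formal $1$-form has a primitive modulo forms with coefficients in $\mathfrak m^{p-1}$.

The $i$-th gap lies between $i$ and $2i-1$. Considering $4\mu+1\le i\le5\mu+1$, we find a visible gap $b$ with $4\mu<b\le10\mu+1$. Let $\ell$ be a prime dividing $b$. At least $b/2$ integers $x\in(0,b)$ are prime to $\ell$, and for each of them $x$ or $b-x$ is a gap. So at least $b/4>\mu$ gaps below $b$ are prime to $\ell$, and one of them is visible.

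The visible gaps up to $b$ thus have greatest common divisor $1$. The semigroup they generate omits fewer than $b^2\le121\mu^2$ positive integers. Summing over $y\in D$, we see that Lemma 3 applies with $\delta=242\mu^3$. ∎

## 3. The Galois action

From now on $C$ satisfies the hypotheses of Theorem 1 and $g$ is large. All implied constants and $o(1)$ terms depend only on $r$ and $a$. Put $d=d(C)$.

### Notation

Let $J=J(C)$, $\Lambda=H_1(J,\mathbb Z)$ and $V=\Lambda\otimes\mathbb Q$. Let $E$ be the principal Riemann form and $\dagger$ its Rosati involution. Let $G$ be the automorphism group of the polarized Jacobian. By Torelli and Hurwitz, $|G|\le168g$.

The centre $Z=\prod Z_i$ of $\operatorname{End}^0(J)$ is a product of CM fields, of total degree at most $2r$. Put $\tilde\Lambda=\mathcal O_Z\Lambda$. Let $L\subset\mathbb C$ be the compositum of the images of all homomorphisms $\theta:Z\to\mathbb C$. It is a Galois CM field of degree $O(1)$.

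Let $\Phi$ be the set of $\theta$ occurring in $\operatorname{Lie}J$, and put
$$\Psi_\theta=\{\tau\in\operatorname{Gal}(L/\mathbb Q):\tau^{-1}\theta\in\Phi\}.$$
The reflex norm is the homomorphism of tori $N:L^\times\to Z^\times$ given by
$$\theta N(x)=\prod_{\tau\in\Psi_\theta}\tau(x).$$
Its image is the Mumford–Tate group, whose commutant is $\operatorname{End}^0(J)$. Since $Z$ is the centre of that commutant, the CM types $\Psi_\theta$ are pairwise distinct.

For a finite idele $s$ of $L$, let $|s|\in\mathbb Q_{>0}$ be the norm of its ideal. The main theorem of complex multiplication [Mi] says the following, for the appropriate normalization of the Artin map. If $\sigma\in\operatorname{Aut}(\mathbb C/L)$ induces the Artin symbol of $s$, then the $\sigma$-conjugate of the polarized Jacobian is $(V_\mathbb R/N(s)\Lambda,\ |s|^{-1}E)$.

Consider the group
$$\Gamma=\{(s,\gamma)\in\mathbb A_{L,f}^\times\times\operatorname{End}^0(J)^\times:\ \gamma\Lambda=N(s)\Lambda,\ \gamma^\dagger\gamma=|s|\}.$$
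Its projection to the ideles has kernel $G$. By the main theorem, its image has index at most $d$.

We use two theorems of Tsimerman [Ts]. Let $B$ be a simple CM abelian variety of dimension at most $r$, with $\operatorname{End}B=\mathcal O_K$.

* **(T1)** $h(B)\ll_{r,\varepsilon}|\operatorname{disc}K|^\varepsilon$ for every $\varepsilon>0$.
* **(T2)** The field of moduli of $B$, with a polarization, has degree $\gg_r|\operatorname{disc}K|^{\kappa}$ for some $\kappa=\kappa(r)>0$.

### Two consequences of the bound on $d$

**Lemma 5.** *We have $|\operatorname{disc}Z_i|\le g^{O(1)}$ for every $i$, and hence $|\operatorname{disc}L|\le g^{O(1)}$.*

*Proof.* Fix $i$ and let $V_i$ be the corresponding summand of $V$. For $(s,\gamma)\in\Gamma$, let $\mathfrak a$ be the ideal of $Z_i$ defined by $N(s)$. Let $\operatorname{Tr}\gamma$ be the $Z_i$-linear trace on $V_i$. Let $S\subset\operatorname{Cl}(Z_i)$ be the group of classes of these ideals $\mathfrak a$.

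The group $\Gamma$ acts by conjugation on $\operatorname{End}_{Z_i}(V_i)\otimes_{Z_i,\theta}\mathbb C$. The pairs $(xu,N(x))$, with $x\in L^\times$, $u\in\hat{\mathcal O}_L^\times$ and $N(u)\Lambda=\Lambda$, form a central subgroup of finite index. It acts trivially and maps trivially to $S$, so we can average over the finite quotient.

The eigenvalues of $\gamma$ have absolute value $|s|^{1/2}$. The character of our representation is therefore $|\theta(\operatorname{Tr}\gamma)|^2/|s|$, which is at most $g^2$. Its average is at least $1$, because the identity endomorphism is invariant.

Since $\gamma\tilde\Lambda=N(s)\tilde\Lambda$, we have $\operatorname{Tr}\gamma\in\mathfrak a$. Also $\mathfrak a\bar{\mathfrak a}=(|s|)$. If $\operatorname{Tr}\gamma\ne0$, then $(\operatorname{Tr}\gamma)\mathfrak a^{-1}$ is thus an integral ideal of norm at most $g^{2r}$. There are $g^{O(1)}$ such ideals. So the character is supported over $g^{O(1)}$ elements of $S$, and averaging gives $|S|\le g^{O(1)}$.

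The image of the reflex norm $\operatorname{Cl}(L)\to\operatorname{Cl}(Z_i)$ has order at most $d|S|$. Let $B$ be a polarized abelian variety isogenous to the $i$-th simple factor, with $\operatorname{End}B=\mathcal O_{Z_i}$. By the main theorem, it has at most $2^rd|S|$ conjugates over $L$. Here the factor $2^r$ bounds the number of totally positive units of the real subfield modulo squares of units, which accounts for the polarizations. Now apply (T2). ∎

Put $U=\hat{\mathcal O}_L^\times$.

**Lemma 6.** *There are an integer $1\le m\le g^{O(1)}$ and a homomorphism $\rho:U\to\operatorname{End}^0(J)^\times$ with open kernel such that, for all $u\in U$,*
$$\rho(u)^\dagger\rho(u)=1,\qquad\rho(u)\Lambda=N(u)^m\Lambda.\tag{2}$$

*Proof.* Let $\Gamma_U\subset\Gamma$ be the inverse image of $U$. Its image $U'\subset U$ has index $d'\le d$. Conjugation gives a homomorphism $U'\to\operatorname{Out}(G)$. The image is abelian, so its exponent $m_1$ is the order of one of its elements. By Horoševskiĭ's theorem [Ho], an automorphism of a finite group $G$ has order at most $|G|$. Thus $m_1\le|G|$.

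Let $\Gamma'$ be the centralizer of $G$ in $\Gamma_U$, and let $z$ be the order of the centre of $G$. Each $u^{d'm_1}$ has a lift to $\Gamma'$, unique up to the centre of $G$. Commutators in $\Gamma'$ lie in that centre, so they are central in $\Gamma'$ and killed by $z$. Hence $x\mapsto x^{2z}$ is a homomorphism on $\Gamma'$.

Put $m=2zd'm_1$, and define $(u^m,\rho(u))$ to be the $2z$-th power of any such lift. This is well defined and multiplicative. If $N(u)\Lambda=\Lambda$, then $(u^{d'm_1},1)$ is a lift, so $\rho(u)=1$. ∎

Each $\rho(u)$ preserves $\tilde\Lambda$. Let $\chi_1,\dots,\chi_{2g}$ be the characters of $\rho$ on $V\otimes\overline{\mathbb Q}$, with multiplicity, and let $n_i$ be the order of $\chi_i$. Since $\rho$ is rational, Euler's function satisfies $\phi(n_i)\le2g$. Thus $n_i\le g^{O(1)}$.

## 4. An upper bound for the height

A subscript $p$ on a lattice or vector space denotes $p$-adic completion.

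**Lemma 7.** *For every prime $p$, the group $\tilde\Lambda_p/\Lambda_p$ is killed by a power $p^{k_p}\le(pg)^{O(1)}$.*

*Proof.* The linear forms $x\mapsto x_\theta=\sum_{\tau\in\Psi_\theta}\tau(x)$ on $L$ are distinct. By Lemma 5 and Minkowski's theorem, $\mathcal O_L$ contains a $\mathbb Q$-basis of $L$ all of whose conjugates have size at most $g^{O(1)}$. Choose a bounded integral combination $x$ of this basis for which the $x_\theta$ are distinct.

Let $q$ be the largest power of $p$ dividing some $n_i$. Put $u=\exp(2px)^q\in(\mathcal O_L\otimes\mathbb Z_p)^\times$. As $\exp(2px)$ lies in a pro-$p$ group, $\rho(u)=1$. By (2), $y=N(u)^m$ preserves $\Lambda_p$.

The conjugates of $y$ are $\exp(2pqm\,x_\theta)$. The discriminant of $\mathbb Z_p[y]$ therefore has the same valuation as the nonzero integer
$$\Delta=\prod_{\theta\ne\theta'}2pqm\,(x_\theta-x_{\theta'}).$$
Thus $\Delta\mathcal O_Z\subset\mathbb Z_p[y]$, and $|\Delta|\le(pg)^{O(1)}$. ∎

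**Proposition 8.** *We have $h(J)\le g^{1+o(1)}$.*

*Proof.* The abelian variety $V_\mathbb R/\tilde\Lambda$ is a product of at most $g$ simple CM abelian varieties with maximal endomorphism rings. By Lemma 5 and (T1), its height is at most $g^{1+o(1)}$. An isogeny changes the height by at most half the logarithm of its degree. So it suffices to prove
$$\log[\tilde\Lambda:\Lambda]\le g^{1+o(1)}.\tag{3}$$

For each $p$, fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. Let $\Theta_p$ be the prime-to-$p$ torsion subgroup of $(\mathcal O_L\otimes\mathbb Z_p)^\times$. Let $U^p\subset U$ be the product of the factors away from $p$.

*Step 1: counting primes.* Call $p$ *$M$-bad* if $p\mid M\operatorname{disc}L$, or if $(\theta N/\theta'N)^M$ is trivial on $\Theta_p$ for some $\theta\ne\theta'$. We claim that for $M\le g^{O(1)}$ there are at most $g^{o(1)}$ such primes, each of size at most $g^{O(1)}$.

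Only unramified primes of the second kind need attention. The group $\Theta_p$ is a product of groups $\mathbb F_{p^f}^\times$. Since $\Psi_\theta\ne\Psi_{\theta'}$, on one of these the character $\theta N/\theta'N$ has the form $x\mapsto x^{F(p)}$. Here $F\neq0$ is a polynomial of degree less than $f$ with coefficients in $\{0,\pm1\}$. Thus $p^f-1$ divides $MF(p)$.

Some irreducible factor $F_1$ of $X^f-1$ is coprime to $F$. Then $F_1(p)$ divides the nonzero integer $M\operatorname{Res}(F,F_1)$. There are $O(1)$ possible pairs $(F,F_1)$, so the divisor bound proves the claim.

*Step 2: a criterion for stability under $\mathcal O_Z$.* Let $I$ be a Galois-stable set of characters $\chi_i$, all of order prime to $p$. Let $V_I\subset V$ be the rational subspace defined by their eigenspaces. Suppose there are no $\chi,\chi'\in I$ and $\theta\ne\theta'$ with
$$\chi=\chi'\ \text{ on }U^p,\qquad\chi/\chi'=(\theta N/\theta'N)^m\ \text{ on }\Theta_p.\tag{4}$$
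We claim that $(\Lambda\cap V_I)_p$ is stable under $\mathcal O_Z$.

By (2), this lattice is preserved by the operators $N(u_p)^{-m}\rho(u)$ for $u\in\Theta_p\times U^p$. They act on it as a finite abelian group of order prime to $p$, with characters of the form $(\theta N)^{-m}\chi$. By assumption, different $\theta$ give disjoint sets of characters. So the projector onto each $\theta$-eigenspace is a $\overline{\mathbb Z}_p$-linear combination of these operators. The claim follows.

Take for $I$ the set of all the $\chi_i$. We find that $\tilde\Lambda_p=\Lambda_p$ unless $p$ is $mn_in_j$-bad for some $i,j$. Hence only primes $p\le g^{O(1)}$ contribute to (3).

*Step 3: each character is responsible for few primes.* Call $p$ *exceptional for $\chi_i$* if $p$ is $mn_i$-bad, or if the order of $\chi_i|_{\Theta_p}$ does not divide the order of $\chi_i|_{U^p}$.

For each prime $\ell\mid n_i$, at most one $p$ can make the $\ell$-part of the first order exceed that of the second. This is because $\Theta_{p'}\subset U^p$ for $p'\ne p$. With Step 1, each $\chi_i$ therefore has at most $g^{o(1)}$ exceptional primes. If $b_p$ is the number of $i$ for which $p$ is exceptional, then
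$$\sum_pb_p\le g^{1+o(1)}.$$

Fix $p$, and let $I$ consist of the characters for which $p$ is not exceptional. Suppose $\chi,\chi'\in I$ satisfy (4), and let $n$ be their common order on $U^p$. Both then have order dividing $n$ on $\Theta_p$. So $p$ is $mn$-bad. As $n$ divides the order of $\chi$, this makes $p$ exceptional for $\chi$, a contradiction.

Thus Step 2 applies to $I$. It follows that $\tilde\Lambda_p/\Lambda_p$ is a quotient of $\mathcal O_Z\otimes(\Lambda/(\Lambda\cap V_I))_p$, and so has at most $2rb_p$ generators. Lemma 7 gives $\log[\tilde\Lambda:\Lambda]\ll\log g\sum_pb_p$, which proves (3). ∎

## 5. Choosing primes

Put $P=\sqrt g/10$. Let $\mathcal P_0$ be the set of primes in $(P/2,P]$ that are unramified in $L$ and whose Frobenius is complex conjugation. These are the unramified primes in that interval that split completely in the real subfield $L_0$ but not in $L$.

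By (Z) and the explicit formula, the Chebyshev function of $F\in\{L_0,L\}$ satisfies
$$\psi_F(x)=x+O\big(x^\beta\log^2(x|\operatorname{disc}F|)\big).$$
Both fields are Galois over $\mathbb Q$, so Lemma 5 gives
$$|\mathcal P_0|=(1+o(1))\frac{P}{2[L:\mathbb Q]\log P}.\tag{5}$$
This is the only use of (Z). If $L$ ranges over a fixed finite set, (5) follows from the classical prime ideal theorem.

For $p\in\mathcal P_0$, write $p+1=jn$, where $j$ collects the prime factors not exceeding $y=(\log g)^3$.

**Lemma 9.** *All but $o(P/\log P)$ primes in $\mathcal P_0$ have the following properties.*

1. *$j\le P^{0.01}$ and $\gcd(n,2m)=1$.*
2. *At most $g/50$ of the $n_i$ have a common factor with $n$.*
3. *At most $P^{1.02}$ of the $n_i$ are divisible by $n$.*

*Proof.* By Rankin's trick, the number of integers up to $P+1$ with a $y$-smooth divisor exceeding $P^{0.01}$ is at most
$$(P+1)P^{-0.0025}\prod_{\ell\le y}(1-\ell^{-3/4})^{-1}=P^{0.9975+o(1)}.$$

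An integer $M\le g^{O(1)}$ has $O(\log g)$ prime factors. So the number of $p$ with $\gcd(n,M)>1$ is $O(P\log g/y)=O(P/\log^2g)$. Taking $M=2m$ completes part 1. Summing over $M=n_i$ shows that part 2 fails for $O(P/\log^2g)$ primes.

For each $i$, the divisor bound shows that at most $P^{0.01+o(1)}$ primes have $j\le P^{0.01}$ and $n\mid n_i$. The sum over $i$ is at most $P^{2.01+o(1)}$. So at most $P^{0.99+o(1)}$ primes satisfy part 1 and fail part 3. ∎

Let $\mathcal P$ be the set of primes with these properties. By (5),
$$\sum_{p\in\mathcal P}\log p\gg P.\tag{6}$$

## 6. The reduction at a prime of $\mathcal P$

Put $\mu=\lfloor P^{0.04}\rfloor$. The curve $C$ is defined over $\overline{\mathbb Q}$, and $J$ has potentially good reduction everywhere [ST].

Fix $p\in\mathcal P$ and any place $v$ of $\overline{\mathbb Q}$ above $p$. Over a sufficiently large ring $O$ as in §2, let $\mathcal X$ be the minimal regular model of $C$, which is semistable, and let $\mathcal J$ be the abelian scheme extending $J$. The special fibre $Y$ is a tree of smooth curves. The special fibre of $\mathcal J$ is the polarized product $J_0=\prod_cJ(c)$.

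**Proposition 10.** *Every component of $Y$ has genus at most $g/200$. There is a set $\Sigma$ of components, of total genus at least $0.97g$, that satisfies the hypotheses of Proposition 4.*

*Proof.* *Step 1: the $p$-divisible group.* Let $\mathfrak p$ be the prime of $L$ below $v$. Then $L_\mathfrak p$ is the unramified quadratic extension of $\mathbb Q_p$. Each $\Psi_\theta$ contains exactly one of the two elements of the decomposition group. So the restriction of $N$ to $L_\mathfrak p^\times$ extends to an algebra embedding
$$\iota:L_\mathfrak p\to Z\otimes\mathbb Q_p.$$
This makes $V_p$ a $g$-dimensional vector space over $L_\mathfrak p$.

By the description of the Galois representation of a CM abelian variety [ST, §7], an open subgroup of inertia acts on $V_p$ through $\iota$ composed with the Lubin–Tate character. After enlarging $O$, we therefore have $V_p\cong V_p(\mathcal G)^g$. Here $\mathcal G$ is the Lubin–Tate group of $L_\mathfrak p$. It has dimension $1$ and height $2$, and is defined over $W(k)$.

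A lattice in a vector space over a quadratic extension is a direct sum of lattices in lines [Ba]. Apply this to $\Lambda_p$. The summands are Galois-stable, because Galois acts by scalars that preserve $\Lambda_p$. Tate's full faithfulness theorem [Ta] then gives
$$\mathcal J[p^\infty]=\mathcal G_1\times\dots\times\mathcal G_g,$$
with each $\mathcal G_i$ isogenous to $\mathcal G$.

Thus $J_0$ is superspecial, and every component $c$ has zero Cartier operator. Ekedahl's theorem [Ek] says that such a curve has genus at most $p(p-1)/2$. This is at most $g/200$.

*Step 2: an automorphism of $J_0$.* Let $n$ be as in Lemma 9. Choose $\zeta\in\mathcal O_{L_\mathfrak p}^\times\subset U$ of order $n$, and put
$$\gamma=\rho(\zeta),\qquad u=\zeta^m,\qquad T=\iota(u)^{-1}\gamma.$$
Then $u$ has odd order $n>2$, and $\bar u=u^{-1}$. In particular $\mathbb Z_p[u]=\mathcal O_{L_\mathfrak p}$. By (2), $\gamma$ preserves $\Lambda_\ell$ for $\ell\ne p$, and $T$ preserves $\Lambda_p$.

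Being $L_\mathfrak p$-linear, $T$ is an automorphism of $\mathcal J[p^\infty]$. The scalar $\iota(u)$ induces a quasi-isogeny of finite order on each $\mathcal G_i$. The endomorphism ring of the special fibre of $\mathcal G_i$ is the maximal order of a $p$-adic division algebra, so it contains every element of finite order.

Hence the reduction $\gamma_0$ of $\gamma$ is integral at every prime. It is an automorphism of the polarized abelian variety $J_0$, although $\gamma$ need not be an automorphism of $J$.

*Step 3: the set $\Sigma$.* The automorphism $\gamma_0$ permutes the indecomposable factors $J(c)$. Let $\Sigma$ be the set of components of positive genus for which $\gamma_0$ restricts to the identity of $J(c)$. By Lemma 9(2), the fixed locus of $\gamma_0$ has codimension at most $g/100$.

On an orbit of at least two factors, the fixed locus has at most half the dimension. On a stable factor of dimension $1$ with nontrivial action, it has dimension $0$. On a stable factor with $g_c\ge2$ and nontrivial action, $\gamma_0$ has odd order, so by Torelli it comes from an automorphism of $c$ of order at least $3$. By Riemann–Hurwitz, the fixed locus then has dimension at most $(g_c+2)/3\le2g_c/3$.

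So the components outside $\Sigma$ have total genus at most $3g/100$.

*Step 4: the fixed quotient is constant modulo $p$.* Let $B=\ker(\gamma-1)^0$ and $A=J/(\gamma-1)J$, clearing denominators in $\gamma-1$. Put $\operatorname{pr}=\frac1n\sum_{i=0}^{n-1}\gamma^i$. The homology lattices of $B$ and $A$ are $\Lambda\cap V^\gamma$ and $\operatorname{pr}\Lambda$.

The lattice $\operatorname{pr}\Lambda_p$ is stable under $T$, which acts on it as $\iota(u)^{-1}$. It is therefore a free $\mathcal O_{L_\mathfrak p}$-module. By Tate's theorem, the abelian scheme $\mathcal A$ extending $A$ has $p$-divisible group $\mathcal G^{\dim A}$.

Since $W(k)\to R$ factors through $k$, this $p$-divisible group is constant over $R$. By the Serre–Tate theorem, a deformation of an abelian variety over $R$ is determined by the deformation of its $p$-divisible group. Hence
$$\mathcal A_R\cong A_0\times_kR,\tag{7}$$
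where $A_0$ is the special fibre.

*Step 5: the isogeny $B\to A$ has small degree at $p$.* We have $T^n=1$ and $p\nmid n$. So $\Lambda_p=\Lambda_1\oplus\Lambda_2$, where $\Lambda_1$ is the kernel of $T^2-(u+u^{-1})T+1$ and $\Lambda_2$ is the kernel of the complementary factor of $T^n-1$. Then
$$\Lambda_1\otimes\mathbb Q_p=\ker(\gamma-1)\oplus\ker(\gamma-\iota(u)^2),\qquad\operatorname{pr}\Lambda_2=0.$$

Let $\nu$ be the $L_\mathfrak p$-dimension of the second kernel. The element $u^2$ has order $n$, and all primitive $n$-th roots of unity have the same multiplicity as eigenvalues of $\gamma$. By Lemma 9,
$$\nu\le P^{1.02}/\phi(n)\le P^{0.03+o(1)}.$$

The $p$-part of the kernel of $B\to A$ is $\operatorname{pr}\Lambda_p/(\Lambda\cap V^\gamma)_p$. It is a quotient of $\Lambda_1/(\Lambda\cap V^\gamma)_p$, so it has at most $2\nu$ generators. It is killed by $p^{k_p}$, since $\operatorname{pr}$ preserves $\tilde\Lambda_p$. As $p\asymp\sqrt g$, Lemma 7 gives $k_p=O(1)$. Therefore
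$$v_p(\deg(B\to A))\le2\nu k_p\le\mu.\tag{8}$$

*Step 6: the morphism.* Write $J_0=J_\Sigma\times J'$, where $J'$ is the product of the remaining factors. Let $\alpha:J_0\to A_0$ be the reduction of $J\to A$, and put $A'=A_0/\alpha(J')$.

The image in $J_0$ of the reduction of $B$ is the identity component of the fixed locus of $\gamma_0$. It has the form $J_\Sigma\times B'$ with $B'\subset J'$. The restriction of $\alpha$ to it is an isogeny whose degree divides $\deg(B\to A)$.

Since $J'=B'+(\gamma_0-1)J'$, we have $\alpha(J')=\alpha(B')$. So $J_\Sigma\to A'$ is an isogeny, and its kernel is the projection of $\ker(\alpha|_{J_\Sigma\times B'})$. By (8), its degree has $p$-adic valuation at most $\mu$.

Finally, an Abel–Jacobi map $C\to J$ extends to $\mathcal X\to\mathcal J$, because $\mathcal X$ is regular and abelian varieties contain no rational curves. Its special fibre is an Abel–Jacobi map of $Y$. Using (7), we obtain the required $k$-morphism
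$$\mathcal X_R\to\mathcal J_R\to\mathcal A_R\to A_0\to A'.$$
The inequality $p>10\mu+1$ holds for large $g$. ∎

For any finite place $v$, define
$$\mathcal D_v=\sum_{c,c'}g_cg_{c'}\operatorname{dist}(c,c')\ge0,$$
the sum being over ordered pairs of components of the reduction at $v$.

Suppose $v$ lies above a prime of $\mathcal P$, and let $c\in\Sigma$. By Propositions 4 and 10, the members of $\Sigma$ at distance less than $1/(972\mu^3)$ from $c$ have total genus at most $g/200+242\mu^3\le g/100$. Hence
$$\mathcal D_v\ge\frac{0.97g\cdot0.96g}{972\mu^3}\gg g^2P^{-0.12}.\tag{9}$$

## 7. Proof of Theorem 1

Let $F$ be a number field over which $C$ has semistable reduction. Write $q_v$ for the order of the residue field at $v$, and $p_v$ for its characteristic. We use three results from Arakelov theory.

* **Noether's formula** [Fa, MB]:
$$12[F:\mathbb Q]\,h(J)=\omega^2+\sum_v\delta_v\log q_v+\sum_{\sigma:F\to\mathbb C}\delta(C_\sigma)+O(g[F:\mathbb Q]).$$
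Here $\omega$ is the Arakelov dualizing sheaf of the minimal regular model, $\delta_v$ is the number of geometric nodes at $v$, and $\delta$ is Faltings' invariant. The last term is a normalization constant.

* **Zhang's inequality** [Z1]: $\omega^2\ge\sum_v\varepsilon_v\log q_v$. When the reduction is a tree, a node separating genus $i$ from genus $g-i$ contributes $4i(g-i)/g-1$ to $\varepsilon_v$ [Z2, §4].

* **Wilms' inequality** [Wi]: $\delta(X)>-2g\log(2\pi^4)$ for every compact Riemann surface $X$ of genus $g\geq 1$.

If $v$ has ramification index $e_v$, the sum of $i(g-i)$ over the nodes at $v$ equals $e_v\mathcal D_v/2$. The three results therefore give
$$12\,h(J)\ge\frac2g\sum_v\frac{[F_v:\mathbb Q_{p_v}]}{[F:\mathbb Q]}\,\mathcal D_v\log p_v-O(g).$$
Keep only the places above $\mathcal P$. By (6) and (9),
$$h(J)\gg gP^{0.88}\gg g^{1.44}.$$
For large $g$ this contradicts Proposition 8. So $g$ is bounded in terms of $r$ and $a$.

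For each remaining $g$, the degree $d(C)$ is bounded. Adding a level-3 structure gives a model of the polarized Jacobian over a number field of bounded degree. By [OS] there are finitely many such principally polarized CM abelian varieties up to geometric isomorphism. Torelli's theorem completes the proof. ∎
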